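\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\title[Collapsing 3-manifolds with a Ricci curvature lower bound]{Seifert fibrations and the Shioya--Yamaguchi classification for collapsing 3-manifolds with a Ricci curvature lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Question}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Int}{int}

\begin{document}

\begin{abstract}
We determine how closed orientable 3-manifolds collapse when the diameter is bounded and only the Ricci curvature is bounded from below. The answer is the one found by Shioya and Yamaguchi for a lower sectional curvature bound. Over a surface the manifolds are Seifert fibered, except that a solid torus kills the fiber along each boundary circle. Over a circle they are sphere or torus bundles, and over an interval they are glued from two of four standard pieces. In particular, Yamaguchi's fibration theorem, which fails under a Ricci lower bound in dimensions at least 4, holds under such a bound for orientable 3-manifolds. The main step is to show that suitable local coverings are automatically noncollapsed, so that Ricci flow can be applied.
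\end{abstract}

\maketitle

\section{Introduction}

This paper is about the way in which a 3-manifold with Ricci curvature bounded below is built over a nearby space of lower dimension.

\begin{defn}\label{def-collapse}
A sequence $M_i$ of closed connected orientable Riemannian 3-manifolds \emph{collapses} to a compact metric space $X$ if
\[
\Ric_{M_i}\geq-2,\qquad \Vol(M_i)\to0,
\]
and there are $\varepsilon_i$-Gromov--Hausdorff approximations $f_i:M_i\to X$ with $\varepsilon_i\to0$.
\end{defn}

Collapse with a lower bound on the \emph{sectional} curvature is well understood in this dimension. Yamaguchi \cite{Y91} proved, in all dimensions, that $M_i$ fibers over $X$ if $X$ is a closed Riemannian manifold. Shioya and Yamaguchi \cite{SY00} described the 3-manifolds $M_i$ for an arbitrary limit $X$. Their proofs rest on Alexandrov geometry, which is not available for Ricci curvature.

\begin{prob}\label{question}
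Do the fibration theorem and the Shioya--Yamaguchi classification hold for 3-manifolds when only the Ricci curvature is bounded below?
\end{prob}

The restriction on the dimension is necessary. In every dimension $n\geq4$, Anderson \cite{A92} constructed almost Ricci-flat manifolds that collapse to flat tori without fibering over them. The three-dimensional problem was recently pointed out as a direction for study by Cucinotta, Magnabosco and Semola \cite{CMS26}.

The topology of the limit is now known. By Colding and Naber \cite{CN12}, there is an integer $k$, the essential dimension, such that all tangent cones at almost every point of $X$ are $\R^k$. Points with this property are called regular. The case $k=1$ is treated in \cite{KL16}, and Bru\`e and Deng \cite{BD26} have settled the case $k=2$. For limits of 3-manifolds these results give the following.

\begin{thm}[\cite{KL16,BD26}]\label{thm-limit}
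Let $(X,p)$ be a pointed Gromov--Hausdorff limit of complete 3-manifolds $(M_i,p_i)$ with $\Ric\geq-2$ and $\Vol(B(p_i,1))\to0$. Then $X$ is a topological manifold, possibly with boundary, whose dimension equals its essential dimension and is at most $2$.
\end{thm}

Less is known about the manifolds $M_i$ themselves. Gromov's vanishing theorem \cite{G82} and geometrization imply that they are graph manifolds, but this does not relate them to $X$. If $X$ is a point, then $\pi_1(M_i)$ is virtually nilpotent by Kapovitch and Wilking \cite{KW11}, so by geometrization a finite cover of $M_i$ is $S^3$, $S^1\times S^2$ or a nilmanifold. If the $M_i$ are tori, then $X$ is a torus by Bru\`e, Naber and Semola \cite{BNS24}. Fibration theorems for Ricci curvature have been proved by Huang, Kong, Rong and Xu \cite{HKRX20}, H.~Huang \cite{H20} and Rong \cite{R22}, and most recently, over singular limits, by J.~Wang \cite{W26}. All of them \emph{assume} that the local universal covers are noncollapsed or almost Euclidean.

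We answer Question \ref{question} affirmatively, with no assumption on coverings or on the limit.

\begin{thm}\label{thm-main}
Suppose that $M_i$ collapses to $X$ in the sense of Definition \ref{def-collapse}. Then for all large $i$ the following hold, with maps $\pi_i$ satisfying $\sup d(\pi_i,f_i)\to0$.

(1) If $X$ is a closed surface, there is a Seifert fibration $\pi_i:M_i\to X$.

(2) If $X$ is a surface with nonempty boundary, then $M_i$ is the union of a Seifert fibered piece $\pi_i:S_i\to X_i$ and one solid torus for each component of $\partial X$. Here $X_i$ is the complement of an open collar of $\partial X$, the collars and the solid tori converge to $\partial X$, and the meridian of each solid torus is a fiber. In particular, $M_i$ is a connected sum of $S^3$, lens spaces, and $1-\chi(X)$ copies of $S^1\times S^2$.

(3) If $X$ is a circle, there is a fiber bundle $\pi_i:M_i\to X$ with fiber $S^2$ or $T^2$.

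(4) If $X$ is an interval, then $M_i=C_i^-\cup(\Sigma\times X_i)\cup C_i^+$, where $X_i$ is a subinterval, $\pi_i$ is the projection onto it, and the caps $C_i^\pm$ converge to the endpoints of $X$. Either $\Sigma=S^2$ and each cap is a ball or $\R P^3$ minus a ball, or $\Sigma=T^2$ and each cap is a solid torus or the orientable $I$-bundle over the Klein bottle.

In (1) and (2), if the flat cone of total angle $\theta$, based at its vertex, is a tangent cone of $X$ at $x$, then a fiber over $x$ has multiplicity at most $2\pi/\theta$.
\end{thm}

Taking $\theta=2\pi$ gives the fibration theorem.

\begin{cor}\label{cor-fibration}
Let $B$ be a closed Riemannian manifold of dimension $1$ or $2$, and let $\varepsilon>0$. There is $\delta>0$ such that every closed orientable 3-manifold $M$ with $\Ric\geq-2$ and $d_{GH}(M,B)<\delta$ is a fiber bundle over $B$, with fiber $S^1$, $S^2$ or $T^2$, whose projection is an $\varepsilon$-Gromov--Hausdorff approximation.
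\end{cor}

\begin{rem}
By Theorem \ref{thm-limit}, the four cases cover every limit other than a point. Apart from this observation, the preprint \cite{BD26} is used only in the last step of the proof of (2). In particular, Corollary \ref{cor-fibration} does not depend on it.
\end{rem}

Our strategy is taken from the work of X.-T.~Huang and S.~Liu \cite{HL24} on volume growth under positive scalar curvature. They need to identify a Ricci limit of 3-manifolds for which no lower volume bound is assumed. They first prove that such a bound holds automatically, and then use the local Ricci flow of Simon and Topping \cite{ST21} to replace the limit by a smooth space. Our manifolds do collapse, so the automatic volume bound has to be found on their local coverings.

\begin{defn}
An \emph{unfolding} of radius $r$ at $x\in M$ is a local isometry $(N,\hat x)\to(M,x)$ from a Riemannian 3-manifold in which the closed ball $\bar B(\hat x,r)$ is compact. Let $v(x,r)$ be the supremum of $\Vol(B(\hat x,r))$ over all such unfoldings. A point $x$ of a limit $X$ of manifolds $M_i$ is \emph{unfoldable} if $\liminf_i v(x_i,r)>0$ for some $r\in(0,1]$ and some $x_i\to x$.
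\end{defn}

The next two propositions are local. In both, $(M_i,p_i)$ are complete orientable 3-manifolds with $\Ric\geq-2$ and $\Vol(B(p_i,1))\to0$. They converge to $(X,p)$ by means of pointed approximations $f_i$, and $X$ is a surface, possibly with boundary.

\begin{prop}\label{prop-noncollapse}
Every point of $\Int X=X\setminus\partial X$ is unfoldable.
\end{prop}

\begin{prop}\label{prop-seifert}
Let $K\subset X$ be a compact set of unfoldable points. After passing to a subsequence, there are an open neighborhood $W$ of $K$, open sets $W_i\subset M_i$, and Seifert fibrations $\pi_i:W_i\to W$ with the following properties.

(a) $W$ is locally bi-H\"older homeomorphic to $\R^2$. In particular $K\cap\partial X=\varnothing$.

(b) $\sup d(\pi_i,f_i)\to0$, and for each compact $K'\subset W$ we have $f_i^{-1}(K')\subset W_i$ for large $i$.

(c) The multiplicity $m(x)$ of the fiber over $x\in W$ does not depend on $i$. If the flat cone of angle $\theta$ is a tangent cone at $x$, then $m(x)\theta\leq2\pi$.
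\end{prop}

The idea of Proposition \ref{prop-noncollapse} is as follows. Map the part of $M_i$ lying over a disk of $X$ smoothly to that disk. The preimage of the center is a 1-cycle of very small diameter. If it is nonzero in real homology, then some short loop has infinite order. If it is zero, then the angular form extends from the outside of the disk to a closed form on the inside. This form has a nonzero period on some short loop, which again has infinite order. Unwinding the loop adds a third dimension to the limit, so the covering cannot collapse.

Ricci flow then turns the given sequence into one that collapses with bounded curvature, without changing the topology of the limit. This gives Proposition \ref{prop-seifert}. Read backwards, it shows that short loops near $\partial X$ have finite order, which leads to the solid tori in (2). For one-dimensional limits we combine Gromov's $\mu$-bubbles with the almost splitting theorem, as in \cite{CLS23,HL24}, with small volume in place of positive scalar curvature.

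\begin{rem}
The quantity $v(x,r)$ is a variant of Rong's local rewinding volume. The principle that short loops of infinite order raise the dimension of the limit of the coverings appears in \cite{KW11} and in the work of Naber and Zhang \cite{NZ16}. Lemma \ref{lem-short} is a version of it that is valid at singular points. Estimating a Ricci flow on local coverings, and comparing the limits by a H\"older estimate, follows \cite{HKRX20} and S.~Huang and B.~Wang \cite{HW20}.
\end{rem}

Section \ref{sec-2} collects facts on coverings and 3-manifolds. Propositions \ref{prop-noncollapse} and \ref{prop-seifert} are proved in Sections \ref{sec-3} and \ref{sec-4}. Section \ref{sec-5} treats two-dimensional limits, and Section \ref{sec-6} one-dimensional limits.

\section{Preliminaries}\label{sec-2}

Suppose that $\Ric\geq-2$, $r\leq1$, $y\in B(x,r/4)$ and $s\leq r/2$. Lift a minimizing geodesic from $x$ to $y$ to an unfolding and apply the Bishop--Gromov inequality there. This gives
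\begin{equation}\label{eq-v}
v(y,s)\geq c\,(s/r)^3\,v(x,r)
\end{equation}
with a universal $c>0$. So unfoldability is an open condition, and it does not depend on the choice of $x_i\to x$.

We will often use that a loop in $B(z,\delta)$ based at $z$ is homotopic, within this ball, to a product of loops at $z$ of length at most $3\delta$. To see this, subdivide the loop and join the division points to $z$.

Consider pointed 3-manifolds $(N_j,q_j)$, not necessarily complete, such that
\begin{equation}\label{eq-blowup}
\bar B(q_j,R_j)\text{ is compact},\qquad R_j\to\infty,\qquad \Ric\geq-\epsilon_j,\qquad\epsilon_j\to0.
\end{equation}
Two results of Cheeger and Colding apply to any pointed limit $Z$ of such a sequence. First, every line in $Z$ splits off isometrically \cite{CC96}. In particular, \emph{two lines in $Z$ that share a ray coincide}. Second, if $\Vol(B(q_j,1))\to0$, then $Z$ has Hausdorff dimension at most $2$ \cite{CC97}.

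\begin{lem}\label{lem-cover}
Suppose that $(N_j,q_j)$ satisfies (\ref{eq-blowup}) and converges to $(\R^k,0)$. Let $(\hat N_j,\hat q_j)$ be connected Riemannian coverings. Then a subsequence of them converges to a product $\R^k\times Y$, with $Y$ a geodesic space, and the covering maps converge to the projection onto $\R^k$. If $k=2$ and $\Vol(B(\hat q_j,1))\to0$, then $Y$ is a point.
\end{lem}

\begin{proof}
The coverings also satisfy (\ref{eq-blowup}), and the covering maps subconverge to a submetry $P:Z\to\R^k$. The first coordinate axis lifts to a line, so $Z=\R\times Z'$. The first component of $P$ is 1-Lipschitz and equals arclength on this line. Hence it is the projection onto $\R$. Now $P$ restricts to a submetry $Z'\to\R^{k-1}$, and we repeat the argument. If $Y$ is not a point, it contains a segment, and then $\R^2\times Y$ has Hausdorff dimension at least $3$.
\end{proof}

By Perelman's work, a closed 3-manifold whose fundamental group has order $1$ or $2$ is $S^3$ or $\R P^3$; see \cite{MT07}. We also need the following classical facts.

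\begin{lem}\label{lem-top}
Let $V$ be a compact connected orientable 3-manifold and let $T$ be a torus component of $\partial V$.

(a) If $\partial V=T$ and $\pi_1(T)\to\pi_1(V)$ is not injective, then $V=(S^1\times D^2)\#N$ with $N$ closed. The meridian is the only slope on $T$ of finite order in $\pi_1(V)$.

(b) If $\partial V$ consists of tori and $\pi_1(T)$ injects as a subgroup of finite index, then $V$ is $T^2\times I$ or the orientable $I$-bundle over the Klein bottle.

(c) The map $\pi_1(T)\to\pi_1(V)$ is not trivial.
\end{lem}

Here (a) follows from the loop theorem, and (b) from \cite[Theorem 10.5]{He76} and the Poincar\'e conjecture. Statement (c) holds because the kernel of $H_1(\partial V;\R)\to H_1(V;\R)$ is isotropic for the intersection form.

Finally, in proving Theorem \ref{thm-main} we may pass to subsequences freely. Indeed, let $e_i\in[0,\infty]$ be the infimum of the approximation errors over all structures on $M_i$ of the asserted kind. The theorem says that $e_i\to0$, and for this it suffices that every subsequence has a further subsequence along which $e_i\to0$.

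\section{Proof of Proposition \ref{prop-noncollapse}}\label{sec-3}

In this section $M_i$ and $X$ are as in Proposition \ref{prop-noncollapse}. The essential dimension of $X$ is at most $2$ because the volume tends to zero, and it is not smaller by \cite{KL16}.

\begin{lem}\label{lem-short}
Let $z_i\to z\in X$, $0<r\leq1$ and $\delta_i\to0$. Let $U_i\subset M_i$ be connected open sets containing $\bar B(z_i,r)$, with universal covers $(\tilde U_i,\tilde z_i)$. If the image $\Gamma_i$ of $\pi_1(B(z_i,\delta_i),z_i)$ in $\pi_1(U_i,z_i)$ is infinite for every $i$, then
\[
\liminf_{i\to\infty}\Vol(B(\tilde z_i,r))>0.
\]
\end{lem}

\begin{proof}
Suppose that these volumes tend to zero along a subsequence. Fix a regular point $y\in B(z,r/10)$, points $y_i\to y$, and lifts $\tilde y_i\in B(\tilde z_i,r/10)$.

\textbf{Claim.} For each $s\in(0,r/10)$ and all large $i$, some $g\in\Gamma_i$ satisfies $s\leq d(g\tilde y_i,\tilde y_i)\leq2s$.

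\textbf{Proof of the claim.} By the Bishop--Gromov inequality, an $s$-separated subset of $B(\tilde z_i,r/5)$ has at most $n=n(r,s)$ points. If there is no such $g$, the triangle inequality shows that
\[
H=\{g\in\Gamma_i: d(g\tilde y_i,\tilde y_i)<s\}
\]
is a subgroup. It is finite because $\bar B(\tilde y_i,s)$ is compact. So $\Gamma_i/H$ is infinite.

The group $\Gamma_i$ is generated by elements that move $\tilde z_i$ by at most $3\delta_i$. The associated Schreier graph on $\Gamma_i/H$ is connected and infinite. Hence words of length at most $n$ represent at least $n+1$ different cosets $gH$. The corresponding points $g\tilde y_i$ are $s$-separated and lie in $B(\tilde z_i,r/10+3n\delta_i)$. This is impossible for large $i$, which proves the claim.

Now let $s_j\to0$. Choose $i=i(j)$ so large that the claim holds for $s_j$, that $(s_j^{-1}U_i,y_i)\to(\R^2,0)$, and that $s_j^{-3}\Vol(B(\tilde z_i,r))\to0$. By Lemma \ref{lem-cover}, the rescaled covering maps subconverge to an isometry onto $\R^2$. By the claim, the fiber of the limit map over $0$ contains two points at distance at least $1$. This is a contradiction.
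\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-noncollapse}]
Let $x\in\Int X$ and $x_i\to x$. Identify a relatively compact open neighborhood $O$ of $x$ homeomorphically with $\R^2$, so that $x=0$. Let $D_t\subset O$ be the closed Euclidean disk of radius $t$. Balls $B(\cdot,\cdot)$ still refer to the metric of $X$. Fix $r\in(0,1]$ such that
\begin{equation}\label{eq-r}
B(x,2r)\subset D_{1/2},\qquad B(y,2r)\subset D_3\quad\text{for all }y\in D_2.
\end{equation}
Suppose that $v(x_i,r)\to0$ along a subsequence.

Let $\psi:X\to S^2=\R^2\cup\{\infty\}$ be the identity on $O$ and $\infty$ elsewhere. This map is uniformly continuous. Extend $\psi\circ f_i$ by $\infty$ to all of $M_i$, average it in $\R^3$ with a fine partition of unity, and project back to $S^2$. We obtain smooth maps $u_i:M_i\to S^2$ whose uniform distance from $\psi\circ f_i$ tends to zero. After a small rotation, $0$ is a regular value. Put
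\[
F_i=u_i^{-1}(0),\qquad V_i=u_i^{-1}(\Int D_1),\qquad U_i=u_i^{-1}(\Int D_4).
\]
Then $F_i$ is a closed oriented 1-manifold, possibly empty, and $F_i\subset B(x_i,\delta_i)$ with $\delta_i\to0$.

\textbf{Case 1:} $[F_i]\neq0$ in $H_1(V_i;\R)$ for infinitely many $i$.

Some loop in $B(x_i,\delta_i)$ then has infinite order in $\pi_1(V_i,x_i)$. By (\ref{eq-r}), $\bar B(x_i,r)\subset V_i$ for large $i$. Lemma \ref{lem-short}, applied to the component of $V_i$ containing $x_i$, contradicts $v(x_i,r)\to0$.

\textbf{Case 2:} $[F_i]=0$ for all large $i$.

Let $\omega$ be a 2-form on $\R^2$ with integral $1$ and compact support in $\Int D_1$, and write $\omega=d\alpha$. Since $u_i:V_i\to\Int D_1$ is proper, the class of $u_i^*\omega$ in $H^2_c(V_i;\R)$ is Poincar\'e dual to $[F_i]$. Hence $u_i^*\omega=d\beta_i$ on $V_i$, where $\beta_i$ has compact support in $V_i$. Extending $\beta_i$ by zero, we obtain a closed form
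\[
a_i=u_i^*\alpha-\beta_i\quad\text{on }U_i.
\]

Triangulate $D_2$ with $0$ as a vertex and with mesh tending to zero as $i\to\infty$. Replace each vertex by an approximating point of $M_i$, using $x_i$ for $0$, and replace each edge by a minimizing geodesic. For large $i$ the resulting graph lies in $U_i$. The circle $\partial D_2$ is replaced by a loop $c$ for which $u_i\circ c$ is uniformly close to $\partial D_2$. Thus $c$ avoids $V_i$, and
\[
\int_ca_i=\int_{u_i\circ c}\alpha=\int_{\partial D_2}\alpha=1.
\]
As a chain, $c$ is the sum of the boundaries of the small geodesic triangles. So $a_i$ has a nonzero period on one of them. This gives a loop of length tending to zero and of infinite order in $\pi_1(U_i,z_i)$, where $z_i$ is one of its vertices. We may assume that $z_i\to z\in D_2$.

Let $\tilde U_i$ be the universal cover of the component of $U_i$ containing the graph. By (\ref{eq-r}) and Lemma \ref{lem-short}, $\Vol(B(\tilde z_i,r))$ is bounded away from zero. Join $z$ to $x$ by a finite chain of points of $D_2$ with consecutive distances less than $r/4$. Approximate this chain in $M_i$ and lift it to $\tilde U_i$. The closed $r$-balls about the lifted points are compact, by (\ref{eq-r}). The Bishop--Gromov inequality along the chain bounds $\Vol(B(\tilde x_i,r))$ away from zero. This again contradicts $v(x_i,r)\to0$.
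\end{proof}

\begin{rem}
Over a base of dimension $k$, Case 2 would produce a cohomology class of degree $k-1$. Such a class yields a covering space only when $k=2$. This is why the argument does not apply to Anderson's 4-manifolds collapsing to $T^3$.
\end{rem}

\section{Proof of Proposition \ref{prop-seifert}}\label{sec-4}

We use five facts about Ricci flows $(N^3,g(t))$, $t\in[0,T]$, which need not be complete. Write $B_t$ and $d_t$ for balls and distances at time $t$. The first four facts are Lemmas 2.2, 3.1, 4.1 and 4.2 of \cite{ST21}.

\begin{itemize}
\item[(R1)] If $B_0(x,r)\Subset N$ and $|\Rm|\leq A/t$, then $B_t(x,r-\beta\sqrt{At})\subset B_0(x,r)$, where $\beta$ is universal.

\item[(R2)] Suppose that $B_t(x,2)\Subset N$ for all $t$, that $|\Rm|\leq A/t$ and $\Ric\geq-\kappa$, and that $T\leq1$. If $y\in B_t(x,1)$ for all $t$, then
\[
\gamma\, d_0(x,y)^{1+4A}\leq d_t(x,y)\leq e^{\kappa t}d_0(x,y),\qquad\gamma=\gamma(A)>0.
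\]

\item[(R3)] Suppose that $\Vol(B_0(x,1))\geq v_0$, and that for all $t$ we have $B_t(x,1)\Subset N$ and $\Ric\geq-1$ on $B_t(x,1)$. Then $|\Rm|(x,t)\leq C_0/t$ for $t\leq\min\{T,\hat T\}$, where $C_0\geq1$ and $\hat T>0$ depend only on $v_0$.

\item[(R4)] Suppose that $B_0(x,2)\Subset N$, and that on this ball $|\Rm|\leq A/t$ with $A\geq1$ and $\Ric_{g(0)}\geq-\delta$. Then $\Ric(x,t)\geq-100A\delta$ for $t\leq\min\{T,\hat S(A,\delta)\}$.
\end{itemize}

The fifth fact combines Hochard's conformal completion with Shi's existence theorem; see \cite[Proposition 4.2]{LT22}. It needs no bound on the injectivity radius.

\begin{itemize}
\item[(R5)] There are universal constants $a\in(0,1]$ and $\Lambda\geq1$ with the following property. If $|\Rm_h|\leq\rho^{-2}$ on $N$, then on $\{x:B_h(x,\rho)\Subset N\}$ there is a Ricci flow starting at $h$, defined for $t\in[0,a\rho^2]$, with $|\Rm|\leq\Lambda\rho^{-2}$.
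\end{itemize}

The next lemma is proved by the extension scheme of Hochard and Simon--Topping. The flow is constructed on the collapsed manifold, while (R3), the only place where volume enters, is applied on an unfolding.

\begin{lem}\label{lem-flow}
For each $\nu>0$ there are $A\geq1$ and $T>0$ such that the following holds. Let $(M^3,g)$ be complete with $\Ric\geq-2$. Let $U\subset M$ be a bounded open set with $v(y,1)>\nu$ for all $y\in U$, and put $U_s=\{y:\bar B(y,s)\subset U\}$. Then there is a Ricci flow on $U_3\times[0,T]$ with $g(0)=g$ and
\[
|\Rm|\leq A/t,\qquad\Ric\geq-200A.
\]
\end{lem}

\begin{proof}
By the Bishop--Gromov inequality, there is $v_0=v_0(\nu)>0$ such that each $y\in U$ has an unfolding of radius $1$ with $\Vol(B(\hat y,\rho))\geq v_0\rho^3$ for all $\rho\leq1$. Take $C_0$ and $\hat T$ from (R3). Set $A=2\Lambda C_0$ and $\rho_0=(200A)^{-1/2}$, and choose $L$ with
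\[
L^{-2}\leq\min\bigl\{\hat T,\ \hat S(A,\tfrac1{100A}),\ (\beta^2A)^{-1}\bigr\}.
\]

\textbf{Claim.} Suppose that a flow starting at $g$ is defined on $U_s\times[0,\tau]$ and satisfies $|\Rm|\leq A/t$. If $\rho:=L\sqrt\tau\leq\rho_0$, then $|\Rm|\leq C_0/t$ on $U_{s+4\rho}\times(0,\tau]$.

\textbf{Proof of the claim.} Let $y\in U_{s+4\rho}$. Pull the flow back to the ball $B(\hat y,4\rho)$ in the unfolding, and rescale parabolically so that $\rho$ becomes $1$. The new flow lives on $B_0(\hat y,4)\times[0,L^{-2}]$, and initially $\Ric\geq-2\rho^2\geq-1/(100A)$. By (R4), $\Ric\geq-1$ on $B_0(\hat y,2)$ at all times. By (R1), $B_t(\hat y,1)\subset B_0(\hat y,2)$. The claim now follows from (R3).

By (R5), applied to a bounded neighborhood of $\bar U$, there is a flow on $U\times[0,t_0]$ with $|\Rm|\leq A/t$ for some small $t_0>0$. Put $s_0=0$.

Suppose that such a flow has been constructed on $U_{s_k}\times[0,t_k]$, and that $L\sqrt{t_k}\leq\rho_0$. By the claim, $|\Rm|\leq C_0/t$ on $U_{s_k+4L\sqrt{t_k}}$. Apply (R5) to $g(t_k)$ on this set, with $\rho^2=t_k/C_0$. In view of (R1), this extends the flow to $U_{s_{k+1}}\times[0,t_{k+1}]$, where
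\[
t_{k+1}=(1+a/C_0)\,t_k,\qquad s_{k+1}=s_k+\bigl(4L+1+\beta\sqrt{C_0}\bigr)\sqrt{t_k}.
\]
On the new time interval $|\Rm|\leq\Lambda C_0/t_k\leq A/t$, so the induction continues.

Since the $t_k$ grow geometrically, $s_k\leq L'\sqrt{t_k}$ with $L'=L'(\nu)$. Choose $T$ so that $L\sqrt T\leq\rho_0$, $L'\sqrt{2T}\leq1$ and $T\leq\hat S(A,2)$. Stop at the first $k$ with $t_k\geq T$. The flow is then defined on $U_1\times[0,T]$, and (R4) gives the Ricci bound on $U_3$.
\end{proof}

We also need the description of collapse in codimension one with bounded curvature. It is due to Fukaya (see \cite{F88} and \cite[\S11]{F90}), and the construction is localized in \cite{CFG92}.

\begin{thm}\label{thm-fukaya}
Let $N_i$ be oriented Riemannian 3-manifolds with uniform bounds on the curvature and each of its derivatives. Let $K_i\subset N_i$ be compact sets whose closed $\rho$-neighborhoods are compact and converge to a two-dimensional space, with $K_i\to K$. Then some neighborhood $W$ of $K$ is a Riemannian 2-orbifold whose singularities are isolated cone points. For large $i$ there are Seifert fibrations $\pi_i:W_i\to W$ with base orbifold $W$, whose distance from the Gromov--Hausdorff approximations tends to zero. The open set $W_i\subset N_i$ eventually contains all points lying over any given compact subset of $W$.
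\end{thm}

Orientability is what excludes mirror points here. The local groups of $W$ act freely on the circle fibers of the frame bundle. So they preserve the direction of these fibers, and hence the transverse orientation.

\begin{proof}[Proof of Proposition \ref{prop-seifert}]
Choose compact sets $K_i\subset M_i$ converging to $K$. By (\ref{eq-v}) and the compactness of $K$, after a fixed dilation of all the metrics we have $v(y,1)>\nu>0$ for all $y\in B(K_i,10)$ and all large $i$. Lemma \ref{lem-flow} gives flows $g_i(t)$ on $B(K_i,7)\times[0,T]$. Decrease $T$ by an amount depending only on $\nu$. Then (R1) and (R2) give, for $y,z\in B(K_i,2)$,
\begin{equation}\label{eq-holder}
\begin{aligned}
\gamma\,d_0(y,z)^{1+4A}\leq d_T(y,z)&\leq2d_0(y,z)&&\text{if }d_0(y,z)<1/2,\\
d_T(y,z)&\geq1/4&&\text{if }d_0(y,z)\geq1/2.
\end{aligned}
\end{equation}
By the Arzel\`a--Ascoli theorem, the functions $\min\{d_{g_i(T)},1/4\}$ subconverge to a metric $d_*$ on $B(K,2)\subset X$. By (\ref{eq-holder}), $d_*$ is locally bi-H\"older equivalent to the metric of $X$, so it defines the same topology.

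Thus the $g_i(T)$-neighborhoods of $K_i$ of a fixed small radius converge, by means of the same maps $f_i$, to a two-dimensional space. Their curvature is bounded by $A/T$, and its derivatives are bounded by Shi's estimates. Theorem \ref{thm-fukaya} gives the fibrations, property (b), and the first assertion of (c). A Riemannian 2-orbifold with only cone points is locally bi-Lipschitz to $\R^2$, so (a) follows.

It remains to bound $m=m(x)$. For this we return to the original metrics. Let $D\Subset W$ be a small open disk about $x$ containing no other cone point. Then $\pi_i^{-1}(D)$ is an open solid torus, and its fundamental group modulo the regular fiber is $\Z/m$. Let $\hat V_i$ be the corresponding $m$-fold covering. A loop that avoids the central fiber lifts to loops in $\hat V_i$ if its projection to $D$ has winding number zero about $x$.

Choose $x_i$ on the central fiber. This fiber lies in $B(x_i,\delta_i)$ with $\delta_i\to0$, and its preimage in $\hat V_i$ is connected. So the $m$ lifts of $x_i$ are within distance $2m\delta_i$ of one another.

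Suppose that $(s_j^{-1}X,x)$ converges to the flat cone $(C_\theta,o)$, where $s_j\to0$. Choose $i=i(j)$ so large that $\delta_i$ and the approximation errors of $f_i$ and $\pi_i$ are $o(s_j)$. The spaces $(s_j^{-1}\hat V_i,\hat x_i)$ satisfy (\ref{eq-blowup}). They subconverge to a space $Z$ with a map $P:Z\to C_\theta$, and $P^{-1}(o)$ is a single point.

Let $w\neq o$, let $B(w,3\eta)$ be a Euclidean disk not containing $o$, and let $w_j\in X$ converge to $w$. Take a path in $X$ from $x$ to $X\setminus D$. If it meets $\bar B(w_j,2\eta s_j)$, replace the part between the first and last visits by a path that approximates an arc of $\partial B(w,2\eta)$. The new path avoids $B(w_j,\eta s_j)$. Hence every loop in this ball has winding number zero about $x$. It follows that $\hat V_i$ is a trivial covering over the corresponding ball of radius $\eta s_j/2$ in $M_i$.

Therefore $P$ is an $m$-sheeted Riemannian covering over $C_\theta\setminus\{o\}$. So $Z$ is a union of flat cones with a common vertex, whose angles add up to $m\theta$. If there were several cones, or one cone of angle greater than $2\pi$, then two different lines through the vertex would share a ray. This is impossible, so $m\theta\leq2\pi$.
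\end{proof}

\section{Parts (1) and (2) of Theorem \ref{thm-main}}\label{sec-5}

\begin{proof}[Proof of (1)]
Every point of $X$ is unfoldable by Proposition \ref{prop-noncollapse}. Apply Proposition \ref{prop-seifert} with $K=X$.
\end{proof}

\begin{proof}[Proof of (2)]
By Proposition \ref{prop-seifert}(a),
\begin{equation}\label{eq-boundary}
\text{no point of }\partial X\text{ is unfoldable along any subsequence.}
\end{equation}
Fix a closed collar $\partial X\times[0,1]$, and put $X^\delta=X\setminus(\partial X\times[0,\delta))$. Apply Propositions \ref{prop-noncollapse} and \ref{prop-seifert} to the sets $X^{1/k}$ and take a diagonal subsequence. We obtain numbers $\delta_i\to0$ and Seifert fibrations $\pi_i$ over $X^{\delta_i}$ with $\sup d(\pi_i,f_i)\to0$, such that the rest of $M_i$ converges into $\partial X$. These fibrations satisfy the multiplicity bound.

Let $\delta\in(0,1)$ be such that no $\pi_i$ has a singular fiber over $\partial X^\delta$. This excludes only countably many values. For large $i$, the boundary of $\pi_i^{-1}(X^\delta)$ consists of one fibered torus for each component of $\partial X$. The collars of different components are a positive distance apart. So each of these tori is the entire boundary of a component $V$ of the closure of $M_i\setminus\pi_i^{-1}(X^\delta)$.

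\textbf{Claim 1.} For large $i$, we have $V=(S^1\times D^2)\#N$ with $N$ closed, and the meridian is a fiber.

\textbf{Proof of Claim 1.} Let $x$ lie on the corresponding component of $\partial X$, and choose $r\leq1$ so that $B(x,2r)$ is disjoint from $X^\delta$. Since $\delta_i\to0$, there are points $x_i\to x$ on regular fibers of $\pi_i$. The diameters of these fibers tend to zero, and $\bar B(x_i,r)\subset\Int V$ for large $i$. By Lemma \ref{lem-short} and (\ref{eq-boundary}), the fiber through $x_i$ has finite order in $\pi_1(V)$ for large $i$. It is freely homotopic in $V$ to a fiber of $\partial V$. The claim follows from Lemma \ref{lem-top}(a).

Now let $\delta=\delta_i'$ tend to zero so slowly that Claim 1 remains valid. Set $X_i=X^{\delta_i'}$ and $S_i=\pi_i^{-1}(X_i)$.

\textbf{Claim 2.} For large $i$, every summand $N$ is $S^3$.

\textbf{Proof of Claim 2.} Otherwise, along a subsequence, some summand $N_i$ has nontrivial fundamental group. It is a connected summand of $M_i$ that is disjoint from $S_i$. Let $\hat M_i$ be the covering of $M_i$ defined by the kernel of the projection $\pi_1(M_i)\to\pi_1(N_i)$. This covering is connected, has more than one sheet, and is trivial over $S_i$.

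Fix $p\in\Int X$ and points $p_i\to p$. Every point of $\hat M_i$ lies within distance $\operatorname{diam}(M_i)$ of a lift of $p_i$. Since $\hat M_i$ is connected, there are distinct lifts $\hat p_i$ and $\hat p_i'$ at uniformly bounded distance. Pass to a pointed limit $\hat X$ of the complete manifolds $\hat M_i$, with limit points $\hat p,\hat p'$ and limit map $P:\hat X\to X$.

A ball of fixed radius about $p_i$ lies in $S_i$, so the covering is trivial over it. Hence the sequence $\hat M_i$ is collapsed, and $\hat p$ and $\hat p'$ have neighborhoods isometric to a neighborhood of $p$. By Theorem \ref{thm-limit}, $\hat X$ is a connected surface and $\hat p,\hat p'\in\Int\hat X$. Join these points by a path $\hat c$ in $\Int\hat X$.

By Proposition \ref{prop-noncollapse}, applied to $\hat M_i$, all points of $\hat c$ are unfoldable. An unfolding of $\hat M_i$, composed with the covering map, is an unfolding of $M_i$. So all points of $P\circ\hat c$ are unfoldable. By (\ref{eq-boundary}), $P\circ\hat c$ lies in a compact subset of $\Int X$.

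Approximate $\hat c$ by paths from $\hat p_i$ to $\hat p_i'$. For large $i$ they project to loops in $S_i$. This contradicts the triviality of the covering over $S_i$, and proves Claim 2.

We have obtained the asserted decomposition. A properly embedded arc in $X_i$ that avoids the singular points determines a sphere in $M_i$, made of the annulus over the arc and two meridian disks. Choose $1-\chi(X)$ disjoint arcs that cut $X_i$ into a disk. Each of them contributes a summand $S^1\times S^2$. Further arcs cut this disk into disks with at most one singular point. Each of those gives a summand that is a union of two solid tori with finite fundamental group, hence $S^3$ or a lens space.
\end{proof}

\section{Parts (3) and (4) of Theorem \ref{thm-main}}\label{sec-6}

In this section $X$ is a circle or an interval. After averaging, we may assume that $f_i$ is continuous. By joining approximations of the points of a fine net with geodesics, we obtain 2-Lipschitz curves $c_i:X\to M_i$ such that $f_i\circ c_i\to\mathrm{id}$ uniformly. Every $y\in M_i$ is joined to $c_i(f_i(y))$ by a geodesic whose length tends to zero uniformly.

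An \emph{arc} will mean a nonempty open interval whose closure is a closed interval in $\Int X$. For an arc $J$, let $U_i(J)$ be the component of $f_i^{-1}(J)$ containing the image under $c_i$ of the midpoint of $J$. If $A\Subset J$, then $f_i^{-1}(A)\subset U_i(J)$ for large $i$. Throughout, how large $i$ must be depends on the finitely many arcs under consideration.

A \emph{cross-section} over an arc $A$ is a closed connected orientable embedded surface in $f_i^{-1}(A)$ whose intersection number with $c_i$ is odd.

\begin{lem}\label{lem-bubble}
For every arc $A$ and all large $i$, there is a cross-section over $A$ that is a sphere or a torus.
\end{lem}

\begin{proof}
Shrink $A$ and write $A=(0,8w)$, where the coordinate is the distance from one endpoint. Smoothing $d(c_i(0),\cdot)$ gives a function $\varphi$ on $f_i^{-1}(A)$ with $|\nabla\varphi|\leq2$ and $\sup|\varphi-f_i|\to0$. By the coarea formula there is $t\in(3w,5w)$ such that $t$ and $t\pm w$ are regular values and $\Area(\{\varphi=t\})\leq2\Vol(M_i)/w$. In the interior of the compact band $\{|\varphi-t|\leq w\}$ set
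\[
h=-\frac{2\pi}{w}\tan\frac{\pi(\varphi-t)}{2w},\qquad\text{so that}\qquad|\nabla h|\leq\frac{h^2}{2}+\frac{2\pi^2}{w^2}.
\]

Let $\Omega_0=\{\varphi<t\}$. In each component of the band that meets both boundary levels, minimize
\[
\Area(\partial\Omega)-\int(1_\Omega-1_{\Omega_0})\,h
\]
among sets $\Omega$ that agree with $\Omega_0$ near the boundary of the band. A smooth minimizer exists \cite[\S3]{CL24}. Since $(1_\Omega-1_{\Omega_0})h\leq0$, comparison with $\Omega_0$ gives $\Area(\partial\Omega)\leq2\Vol(M_i)/w$, which tends to zero.

Each component $\Sigma$ of $\partial\Omega$ has mean curvature $h$. The second variation in the direction of its unit normal $\mathbf n$ gives
\[
\int_\Sigma\bigl(\Ric(\mathbf n,\mathbf n)+|\mathrm{II}|^2+\partial_{\mathbf n}h\bigr)\leq0.
\]
By the Gauss equation, the Gauss--Bonnet theorem and the bound $\mathrm{Sc}\geq-6$,
\[
2\pi\chi(\Sigma)\geq\int_\Sigma\Bigl(\frac{\mathrm{Sc}+h^2}{2}-|\nabla h|\Bigr)\geq-\Bigl(3+\frac{2\pi^2}{w^2}\Bigr)\Area(\Sigma).
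\]
Hence $\chi(\Sigma)\geq0$ for large $i$. Together, these surfaces bound a region of $f_i^{-1}(A)$ that contains $\{\varphi\leq t-w\}$ and is disjoint from $\{\varphi\geq t+w\}$. So one of them has odd intersection number with $c_i$.
\end{proof}

\begin{lem}\label{lem-slide}
Let $J\Subset J'$ be arcs, $t\in J$ and $r>0$. For large $i$, every loop in $U_i(J)$ based at $c_i(t)$ is homotopic in $U_i(J')$, with fixed base point, to a loop in $B(c_i(t),r)$.
\end{lem}

\begin{proof}
Choose $r_0$ so that $J'$ contains the $2r_0$-neighborhood of $J$. We first show the following for all sufficiently small $r$ and all $i\geq i(r)$:
\begin{equation}\label{eq-shrink}
\begin{gathered}
\text{every loop of length at most }10r\text{ based at a point }y\in c_i(\bar J)\\
\text{is homotopic in }B(y,r_0)\text{ to a loop in }B(y,r).
\end{gathered}
\end{equation}
If not, there are $r_j\to0$ and counterexamples based at points $y_j\in M_{i(j)}$, with $i(j)$ so large that $(r_j^{-1}M_{i(j)},y_j)\to(\R,0)$. By Lemma \ref{lem-cover}, the rescaled universal covers of $B(y_j,r_0)$ subconverge to $\R\times Y$. The endpoints of the lifted loops converge to points of $\{0\}\times Y$, which can be joined by a path in $\{0\}\times Y$. Approximations of this path join the original endpoints and project into $B(y_j,r_j)$. This is a contradiction.

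We may decrease $r$ so that (\ref{eq-shrink}) holds. Subdivide the given loop finely, and join each division point $y$ to $c_i(f_i(y))$. This writes the loop as a product of loops of length at most $10r$ based on $c_i(\bar J)$, each conjugated along $c_i$. By (\ref{eq-shrink}), each of these is homotopic to a product of loops of length at most $3r$. Move the base point of such a loop along $c_i$ toward $c_i(t)$, by a parameter step of at most $r$. The resulting loop has length at most $7r$, so (\ref{eq-shrink}) applies again. After finitely many steps, all the loops lie in $B(c_i(t),r)$.
\end{proof}

\begin{lem}\label{lem-carry}
Let $A\Subset J\Subset J'$ be arcs. For large $i$, every cross-section $\Sigma$ over $A$ divides $U_i(J)$ into two components, and $\pi_1(\Sigma)$ and $\pi_1(U_i(J))$ have the same image in $\pi_1(U_i(J'))$.
\end{lem}

\begin{proof}
Choose points $t_-,t_+\in J$ on the two sides of $\bar A$. By Lemma \ref{lem-slide}, every loop in $U_i(J)$ can be homotoped off $\Sigma$, so it has even intersection number with $\Sigma$. Thus $\Sigma$ divides $U_i(J)$ into two components. By the definition of a cross-section, $c_i(t_-)$ and $c_i(t_+)$ lie in different ones. The same argument applies to $U_i(J')$.

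Take a base point on $\Sigma$. In $\pi_1(U_i(J'))$, let $H$ be the image of $\pi_1(\Sigma)$, let $\Gamma$ be the image of $\pi_1(U_i(J))$, and let $G_\pm$ be the images of the fundamental groups of the two closed sides of $\Sigma$ in $U_i(J')$. By van Kampen's theorem, $\pi_1(U_i(J'))=G_-*_HG_+$. In particular $G_-\cap G_+=H$.

Join the base point to $c_i(t_-)$ by a path in $U_i(J)$ on the negative side of $\Sigma$. Lemma \ref{lem-slide}, with $t=t_-$ and $r$ small, then shows that $\Gamma\subset G_-$. Likewise $\Gamma\subset G_+$. Hence $\Gamma=H$.
\end{proof}

Within an oriented arc $J$, write $\Sigma<\Sigma'$ if these are cross-sections over arcs $A,A'\Subset J$ with $\bar A$ to the left of $\bar A'$. They cut $U_i(J)$ into three components. Let $[\Sigma,\Sigma']$ be the closure of the middle one. Join points of $M_i$ to $c_i$ by short geodesics as above. This shows that $[\Sigma,\Sigma']$ lies over any given neighborhood of the closed interval spanned by $A$ and $A'$. It also shows that $[\Sigma,\Sigma']$ contains all points over any given compact set between $\bar A$ and $\bar A'$. Thus it is a compact connected manifold with boundary $\Sigma\cup\Sigma'$. If $\Sigma_0<\Sigma_1<\Sigma_2<\Sigma_3$, then Lemma \ref{lem-carry} gives, for $k=1,2$:
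\begin{equation}\label{eq-carry}
\pi_1(\Sigma_k)\text{ and }\pi_1([\Sigma_1,\Sigma_2])\text{ have the same image in }\pi_1([\Sigma_0,\Sigma_3]).
\end{equation}

\begin{lem}\label{lem-product}
After passing to a subsequence, there are $\Sigma\in\{S^2,T^2\}$ and $\delta_0>0$ with the following property. Let $A_1,A_2$ be arcs with disjoint closures that lie in a common arc of length less than $\delta_0$. For large $i$ there are cross-sections diffeomorphic to $\Sigma$ over $A_1$ and over $A_2$, and the region between any two such cross-sections is diffeomorphic to $\Sigma\times[0,1]$.
\end{lem}

\begin{proof}
\textbf{Case 1:} over every arc there is a spherical cross-section for all large $i$.

Let $\Sigma_1<\Sigma_2$ be spheres, and add cross-sections $\Sigma_0$ and $\Sigma_3$ on the two sides. Then $\pi_1([\Sigma_1,\Sigma_2])$ is a free factor of $\pi_1([\Sigma_0,\Sigma_3])$. It is trivial by (\ref{eq-carry}). By the Poincar\'e conjecture, $[\Sigma_1,\Sigma_2]=S^2\times[0,1]$.

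\textbf{Case 2:} along a subsequence, there is no spherical cross-section over some arc $A_0$.

First let $B$ be any arc over which there is no spherical cross-section. Let $\Sigma_0<\dots<\Sigma_3$ be toral cross-sections over arcs compactly contained in $B$. A compression of $\Sigma_1$ or $\Sigma_2$ in $[\Sigma_0,\Sigma_3]$ would give a homologous sphere, which would be a cross-section over $B$. So both tori are $\pi_1$-injective in $[\Sigma_0,\Sigma_3]$, and therefore so is $[\Sigma_1,\Sigma_2]$. By (\ref{eq-carry}), $\pi_1(\Sigma_1)\to\pi_1([\Sigma_1,\Sigma_2])$ is an isomorphism. Lemma \ref{lem-top}(b) gives $[\Sigma_1,\Sigma_2]=T^2\times[0,1]$.

Let $\delta_0$ be one third of the length of $A_0$. In view of Lemma \ref{lem-bubble} and the last paragraph, it suffices to show that over any arc $B$ of length less than $\delta_0$ there is no spherical cross-section for large $i$. This is clear if $B\subset A_0$. Otherwise $\bar B$ is disjoint from the closed middle third of $A_0$. By symmetry we may assume that it lies to the right.

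Over that middle third we can find tori $T_1<T_2$ that bound a product. Suppose that $S$ is a spherical cross-section over $B$, and choose a cross-section $\Sigma'>S$. Apply (\ref{eq-carry}) to $T_1<T_2<S<\Sigma'$. It shows that $\pi_1(T_2)$ has trivial image in $\pi_1([T_1,\Sigma'])$. Since $[T_1,T_2]$ is a product, the same is true of $\pi_1(T_1)$. This contradicts Lemma \ref{lem-top}(c).
\end{proof}

\begin{proof}[Proof of (3)]
Let $\delta<\delta_0$ be small. Choose cyclically ordered arcs with disjoint closures, such that any two consecutive ones lie in an arc of length less than $\delta$. For large $i$, take cross-sections over them as in Lemma \ref{lem-product}. The products between consecutive cross-sections have disjoint interiors, and adjacent ones lie on opposite sides of their common boundary. Their union is therefore a closed 3-manifold, so it is all of $M_i$. Project each product onto the segment between the midpoints of its two arcs. This defines a bundle map within distance $2\delta$ of $f_i$. Since $\delta$ is arbitrary, (3) follows.
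\end{proof}

\begin{proof}[Proof of (4)]
Carry out the same construction over compact subintervals that exhaust $\Int X$, and let $\delta\to0$ slowly. This gives a decomposition $M_i=C_i^-\cup(\Sigma\times X_i)\cup C_i^+$ with the required convergence properties. It remains to identify a cap, say $C=C_i^-$. Let $G=\pi_1(C)$, and let $H$ be the image of $\pi_1(\partial C)$ in $G$.

\textbf{Claim.} For large $i$, the index of $H$ in $G$ is at most $2$.

\textbf{Proof of the claim.} The open set $U=M_i\setminus C_i^+$ deformation retracts onto $C$. Let $\sigma$ be a shortest geodesic from $C$ to a point over the middle of $X$, and put $q=\sigma(0)\in\partial C$. Then $\sigma$ lies in $U$, and $d(\sigma(s),C)=s$. We have $C\subset B(q,\eta_i)$ with $\eta_i\to0$. So $G$ is generated by elements that move a lift $\tilde q$ in the universal cover $\tilde U$ by at most $3\eta_i$.

Suppose that the index is at least $3$. Then words $g_1,g_2,g_3$ of length at most $2$ represent three different cosets in $G/H$. These cosets label the components of the preimage of $U\setminus C$ in $\tilde U$. Hence the lifts $g_k\tilde\sigma$ run in three different components. A path between two different components meets the preimage of $C$, so
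\[
s+t\leq d(g_k\tilde\sigma(s),g_l\tilde\sigma(t))\leq s+t+12\eta_i\qquad(k\neq l).
\]
If this happens for infinitely many $i$, multiply the distances in $\tilde U$ by $\eta_i^{-1/2}$. The rescaled spaces satisfy (\ref{eq-blowup}). Their limit contains three rays from one point, any two of which form a line. So two different lines share a ray, which is impossible. This proves the claim.

If $\Sigma=S^2$, then $G$ has order at most $2$. So $C$ is a ball or $\R P^3$ minus a ball.

If $\Sigma=T^2$ and $\pi_1(\partial C)$ injects into $G$, then $C$ is the orientable $I$-bundle over the Klein bottle, by Lemma \ref{lem-top}(b). If it does not inject, then $C=(S^1\times D^2)\#N$ by Lemma \ref{lem-top}(a). In this case $H=\Z$ has finite index in $G=\Z*\pi_1(N)$. This forces $\pi_1(N)=1$, so $C$ is a solid torus.
\end{proof}

\end{document}
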